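\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\pmin}{p_{\min}}
\newcommand{\tvd}{d_{\mathrm{TV}}}
\newcommand{\iu}{\mathbf{i}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\title{Learning Mixtures of Linear Regressions at Every Noise Level\\ via Cauchy Kernels}
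\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study parameter recovery for a mixture of $k$ linear regressions with standard Gaussian covariates in $\R^d$, regressors at pairwise distance at least $\Delta$, and Gaussian noise of standard deviation $\sigma$. Polynomial-time algorithms were known only when the noise is zero or polynomially smaller than the separation.

We determine the time and sample complexity at every noise level, up to a constant factor in the exponent. With $s=\max(1,\sigma/\Delta)$, it is $k^{\Theta(s/\log 2s)}$ for $s\le k$ and $(2s/k)^{\Theta(k)}$ for $s>k$, times a polynomial in the remaining parameters. In particular, the regressors and weights can be learned to any inverse-polynomial accuracy in polynomial time when $\sigma=O(\Delta)$, and polynomially many samples do not suffice when $\sigma/\Delta\to\infty$. The algorithm is also optimal up to a polynomial on each individual noisy mixture. Its cost is governed by the least eigenvalue of a Cauchy kernel matrix, and our main technical result is a sharp bound on this eigenvalue for $k$ separated points in arbitrary dimension.
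\end{abstract}

\section{Introduction}

A mixture of linear regressions (MLR) has weights $p_1,\dots,p_k$, regressors $w_1,\dots,w_k\in\R^d$ and a noise rate $\sigma\ge0$. Each sample is a pair $(x,y)$ with $x\sim\N(0,I_d)$ and
\[
y=\ip{w_i}{x}+\eta,\qquad \eta\sim\N(0,\sigma^2),
\]
where the hidden index $i$ is drawn according to the weights. The task is to recover the parameters, assuming that $\|w_i-w_j\|\ge\Delta$ for $i\ne j$.

Chen, Li and Song \cite{CLS20} were the first to beat exponential dependence on $k$. For uniform weights and regressors in the unit ball, their algorithm runs in time $\poly(d)\exp(\widetilde O(\sqrt k))$ without noise. With noise it runs in time $\poly(d)\exp(\widetilde O(\sqrt k/\Delta^2))$ and has error $\Delta/k^{100}+O(\sigma)$. Diakonikolas and Kane \cite{DK20} obtained quasi-polynomial time when the noise is polynomially smaller than $\Delta$. Very recently, Cao, Qi and Wang \cite{CQW26} solved the noiseless problem in polynomial time. With noise, they output a sampler that is close to the mixture in total variation, and along the way they locate each regressor to within a large polynomial multiple of $\sigma$.

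This leaves open parameter recovery when the noise is comparable to the separation or exceeds it. Here the obstacle is partly statistical: mixtures with different regressors can have almost the same distribution. So there are two questions. How many samples are needed, as a function of $k$ and $\sigma/\Delta$? And is there an algorithm whose running time is polynomial in that number? We answer both.

\subsection{Our Contributions}

For $k\ge2$ and $s\ge1$ define
\[
\Psi(k,s)=\begin{cases}\dfrac{s\log k}{\log 2s}&\text{if } s\le k,\\[2ex] k\log(2s/k)&\text{if } s>k.\end{cases}
\]
In the informal statements below, the weights are at least $1/\poly(k)$ and we suppress a polylogarithmic dependence on the norms of the regressors.

\begin{theorem}[Informal, see Corollary~\ref{cor:main}]\label{thm:inf-upper}
If $\sigma\le s\Delta$, then all regressors can be learned to error $\epsilon\Delta$, and all weights to error $\epsilon$, with $\poly(d,k,1/\epsilon)\cdot e^{O(\Psi(k,s))}$ samples and time. Neither $\sigma$ nor the weights need be known.
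\end{theorem}

For $\sigma=O(\Delta)$ this is $\poly(d,k,1/\epsilon)$, and the error can be far below $\sigma$. The exponent $\Psi$ is optimal throughout its range, even for algorithms with unlimited running time.

\begin{theorem}[Informal, see Theorem~\ref{thm:lower}]\label{thm:inf-lower}
If $\sigma=s\Delta$ and $d\ge\log k$, then learning the regressors to error $\Delta/3$ requires $e^{\Omega(\Psi(k,s))}$ samples.
\end{theorem}

Thus the complexity is polynomial in $k$ exactly when $\sigma=O(\Delta)$. Behind both theorems is a statement that makes no separation assumption.

\begin{theorem}[Informal, see Theorems~\ref{thm:alg} and~\ref{thm:instance}]\label{thm:inf-instance}
Let $\sigma>0$ be known up to a factor of two, and let $\lambda$ be the least eigenvalue of the matrix
\[
\left(\frac{1}{1+\|w_i-w_j\|^2/(2\sigma^2)}\right)_{i,j\in[k]}.
\]
Without knowing $\lambda$, one can learn the regressors to error $\epsilon\sigma$ and the weights to error $\epsilon$ in time $\poly(d,k,1/\epsilon,1/\lambda)$. Conversely, on every such mixture, $\Omega(\lambda^{-1/5}/k)$ samples are needed to estimate the weights to small constant relative error, even if the regressors are given.
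\end{theorem}

We have not optimized the polynomials, and in particular we do not retain the nearly linear dependence on $d$ in the sample bound of \cite{CLS20}. For $\sigma=0$, the exact recovery result of \cite{CQW26} is stronger than ours. We do not treat the mixtures of hyperplanes that are also studied in \cite{CLS20}.

\subsection{Related Work}

Before \cite{CLS20}, Li and Liang \cite{LL18} learned noiseless MLRs in time exponential in $k$. Kwon and Caramanis \cite{KC20} proved local convergence of EM when $\sigma\le\Delta/\poly(k)$. Huang and Chen \cite{HC23} handle larger noise in quasi-polynomial time, by a reduction to Gaussian mixtures.

\paragraph{Implicit Moment Tensors.}
Liu and Li \cite{LL22} showed how to work with a moment tensor of high order by projecting it one factor at a time. Diakonikolas and Kane \cite{DK25} generalized the method and applied it to density estimation for MLRs. Lemma~\ref{lem:compress} is their construction. Cao, Qi and Wang \cite{CQW26} reach polynomial order at polynomial cost by weighting with a bounded function of the label. Lemma~\ref{lem:split} has the same effect. It uses a Fourier weight, in the spirit of \cite{CLS20}, and the standard splitting of a Gaussian into independent copies, which appears for Gaussian mixtures in \cite{DD26}. Refining a short list of centers scale by scale follows \cite{DK20,CQW26}. Zhou \cite{Zho26} combines implicit moments with a spectral method for regression with self-selection, where the lifted components are nearly orthogonal. Ours are far from orthogonal.

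\paragraph{Super-Resolution and Kernel Matrices.}
Least eigenvalues of kernel and Vandermonde matrices on separated points have been studied at length, with bounds that depend on the dimension \cite{NW91,Moi15,KNS21}. Huang and Kakade \cite{HK15} use random Gaussian frequencies and diagonal dominance. For our matrix, diagonal dominance gives $k^{-O(s^2)}$.

\paragraph{Lower Bounds.}
A one-dimensional example in \cite{DK20} gives a lower bound of $e^{\Omega(s)}$ at $s\approx k^{2/3}$. Ours matches moments by a counting argument in dimension at most $\log k$, following the approach of Regev and Vijayaraghavan \cite{RV17} for Gaussian mixtures.

\section{Preliminaries}

\subsection{The Model}

Write $\calD_w$ for the law of $(x,\ip wx+\eta)$, where $x\sim\N(0,I_d)$ and $\eta\sim\N(0,\sigma^2)$ are independent.

\begin{definition}
An MLR is a distribution $\calD=\sum_{i=1}^kp_i\calD_{w_i}$ with distinct $w_i$. It has separation $\Delta$ if $\|w_i-w_j\|\ge\Delta$ for all $i\neq j$.
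\end{definition}

Throughout, $k\ge2$. The algorithm is given $k$ and numbers $\pmin,R$ with $p_i\ge\pmin$ and $\|w_i\|\le R$ for all $i$. Note that $k\le1/\pmin$.

\begin{definition}
At scale $\rho>0$, put $\delta_{ij}=\|w_i-w_j\|/\rho$. The \emph{Cauchy kernel matrix} $C=C(\rho)$ has entries $C_{ij}=(1+\delta_{ij}^2/2)^{-1}$. Its least eigenvalue is denoted $\lambda(\rho)$.
\end{definition}

\subsection{Notation}

Logarithms are natural and $\iu=\sqrt{-1}$. We write $\|\cdot\|$ for the Euclidean norm of a vector or tensor. For matrices, $\|\cdot\|_F$ and $\|\cdot\|_{\tr}$ are the Frobenius and trace norms. Shannon entropy is $\mathrm H$. Running time counts operations on real numbers, including elementary functions and Gaussian draws, and a symmetric eigendecomposition has polynomial cost. Implied constants are absolute.

\section{Overview of Techniques}

\subsection{Recovering the Parameters}

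Fix a center $a$. We write the covariate as a normalized sum of $m$ independent Gaussians. A Fourier weight on the residual $y-\ip ax$ then factors over the $m$ pieces. This gives a rank-one unbiased estimator of $\sum_ip_iv_i^{\otimes m}$, where $v_i$ is a point of the unit ball that encodes $w_i$. Its variance in any fixed direction is at most one for every $m$, so $m$ can be polynomially large.

We stack the tensor powers of all orders up to $m$ into a feature vector. Inner products of features are geometric series in $\ip{v_i}{v_j}$, and after damping and rescaling they approximate the Cauchy kernel near $a$. Hence, if $\lambda(\rho)$ is not too small, some linear function of the features has moderate norm, equals about one at $w_i$, and nearly vanishes at the other regressors. We find such a function as a top eigenvector. Reweighting the mixture by its square reveals $w_i$ and $p_i$.

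\subsection{Bounding the Least Eigenvalue}

Let $\Delta=1$. A small eigenvalue gives a signed measure on the regressors whose Fourier transform is tiny at low frequencies. We look at frequencies $\sum_{a\le r}t_ag_a$, where $g_1,\dots,g_r$ are Gaussian and $r=\Theta(\log k)$. Reaching $|t_a|\le t$ costs roughly a factor $e^{O(str)}$. Taking $t$ constant would give $k^{-O(s)}$. To get the sharp exponent we must find a noticeable Fourier coefficient with $t=O(1/\log s)$.

The guiding idea is Macaulay's theorem on Hilbert functions \cite{Mac27}. A set of at most $k$ monomials that is closed under division cannot contain a monomial with degree $M$ in more than $\log k/\log M$ variables. So in most of the $r$ directions, a box of frequencies already spans almost everything that a longer box would. The algebraic proof passes to leading monomials and gives no control of singular values. We replace that passage by a bounded exponential tilt, chosen by a maximum principle, and replace the counting by entropy.

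\section{Roadmap}

Section~\ref{sec:facts} collects the tools we quote. Section~\ref{sec:alg} gives the algorithm. Section~\ref{sec:cond} bounds $\lambda(\rho)$ for separated regressors, and Section~\ref{sec:lower} proves the lower bounds.

\section{Additional Technical Preliminaries}\label{sec:facts}

\begin{fact}[{\cite[Chapter V]{Bha97}; \cite{PS70} for (c)}]\label{fact:matrix}
Let $X,Y\succeq0$ and $0<\beta<1$.
\begin{itemize}
\item[(a)] If $X\preceq Y$ then $X^\beta\preceq Y^\beta$.
\item[(b)] If $V^*V=I$ then $V^*X^\beta V\preceq(V^*XV)^\beta$.
\item[(c)] $\|X^{1/2}-Y^{1/2}\|_F^2\le\|X-Y\|_{\tr}$.
\item[(d)] If $X(t)\succ0$ is smooth and $X(0)=\diag(\gamma_i)$, then at $t=0$
\[
(\tr X^\beta)'=\beta\sum_i\gamma_i^{\beta-1}X'_{ii},\qquad
(\tr X^\beta)''=\beta\sum_i\gamma_i^{\beta-1}X''_{ii}+\beta\sum_{i,j}\frac{\gamma_i^{\beta-1}-\gamma_j^{\beta-1}}{\gamma_i-\gamma_j}|X'_{ij}|^2,
\]
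where the quotient is read as a derivative when $\gamma_i=\gamma_j$.
\end{itemize}
\end{fact}

\begin{fact}[Tur\'an--Nazarov inequality \cite{Naz94}]\label{fact:nazarov}
There is a constant $A_0\ge1$ with the following property. If $f(t)=\sum_{j=1}^kc_je^{\iu\omega_jt}$ with real $\omega_j$, and $E$ is a subset of positive measure of an interval $I$, then $\sup_I|f|\le(A_0|I|/|E|)^{k-1}\sup_E|f|$.
\end{fact}

For $u\ge0$ let $G(u)$ be the matrix with entries $e^{-u\|w_i-w_j\|^2/2}$. For $c\in\R^k$ and $g\sim\N(0,I_d)$,
\begin{equation}\label{eq:rep}
c^\top G(u)c=\E_g\Big|\sum_jc_je^{\iu\sqrt u\ip g{w_j}}\Big|^2\in[0,k\|c\|^2],\qquad C(\rho)=\int_0^\infty e^{-u}G(u/\rho^2)\,du .
\end{equation}
Under separation $\Delta$, diagonal dominance gives $G(u)\succeq I/2$ for $u\ge2\log(2k)/\Delta^2$. So $C(\rho)$ is positive definite, and $\lambda(s\Delta)\ge\frac12(2k)^{-2s^2}$. This already suffices for polynomial time when $\sigma=O(\Delta)$.

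The next fact is the reason that Theorem~\ref{thm:inf-instance} needs $\sigma$ only up to a factor of two.

\begin{fact}
If $0<\sigma\le\rho\le2\sigma$ then $\lambda(\rho)\ge(\lambda(\sigma)/(7k))^8$.
\end{fact}
\begin{proof}
Let $c$ be a unit vector and $q(u)=c^\top G(u/\rho^2)c$. By \eqref{eq:rep} and H\"older's inequality,
\[
c^\top C(\sigma)c\le\int_0^\infty e^{-u/4}q\le\Big(\int_0^\infty e^{-u}q\Big)^{1/8}\Big(\int_0^\infty e^{-u/7}q\Big)^{7/8}\le7k\,(c^\top C(\rho)c)^{1/8}.\qedhere
\]
\end{proof}

\section{Learning All Components via Cauchy Kernels}\label{sec:alg}

This section proves our algorithmic result.

\begin{theorem}\label{thm:alg}
Let $\rho>0$ and $\epsilon\in(0,1)$, and let $\calD$ be an MLR with $\sigma\le\rho$. With probability at least $9/10$, \textsc{Learn}$(\rho,\epsilon)$ (Algorithm~\ref{alg:learn}) uses
\[
\poly\big(d,\,1/\pmin,\,1/\epsilon,\,1/\lambda(\rho),\,\log(2+R/\rho)\big)
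\]
samples and time, and returns $k$ pairs which, after reordering, satisfy $\|\hat w_i-w_i\|\le\epsilon\rho$ and $|\hat p_i-p_i|\le\epsilon$.
\end{theorem}

Section~\ref{sec:moments} builds the features and Section~\ref{sec:kernel} relates them to $C(\rho)$. Section~\ref{sec:locate} finds the components near a given center, and Section~\ref{sec:learn} assembles the algorithm.

\subsection{Estimating Moments of High Order}\label{sec:moments}

Fix a center $a\in\R^d$, a scale $\rho\ge\sigma$, and $h\in(0,1)$. Define
\[
b_i=\frac{w_i-a}{\rho},\qquad \kappa_i=\exp\Big(-\frac{h^2}2\big(\|b_i\|^2+\sigma^2/\rho^2\big)\Big),\qquad v_i=\kappa_i\,(1,hb_i)\in\R^{d+1}.
\]
Then $\|v_i\|\le1$ and $\delta_{ij}=\|b_i-b_j\|$.

\begin{lemma}\label{lem:split}
For each $n\ge1$, one sample from $\calD$ yields a random complex rank-one tensor $X_n$ with $\E X_n=\sum_ip_iv_i^{\otimes n}$ and $\E|\ip T{X_n}|^2=\|T\|^2$ for every fixed tensor $T$.
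\end{lemma}
\begin{proof}
Given $(x,y)$, draw independent $z^1,\dots,z^n\sim\N(0,I_d)$ with average $\bar z$, and put $x^l=x/\sqrt n+z^l-\bar z$. Computing covariances shows that the $x^l$ are independent standard Gaussians. They are independent of the hidden index and the noise, and their sum is $\sqrt n\,x$. Let
\[
X_n=\exp\Big(-\iu h\sqrt n\,\frac{y-\ip ax}{\rho}\Big)\bigotimes_{l=1}^n(1,\iu x^l).
\]
In component $i$ the scalar factor equals $e^{-\iu h\sqrt n\eta/\rho}\prod_le^{-\iu h\ip{b_i}{x^l}}$. The noise term has mean $e^{-nh^2\sigma^2/(2\rho^2)}$, and $\E[e^{-\iu h\ip{b_i}{x^l}}(1,\iu x^l)]=e^{-h^2\|b_i\|^2/2}(1,hb_i)$. This gives the mean. The scalar factor has modulus one and the entries of the tensor product are orthonormal in $L^2$, which gives the second moment.
\end{proof}

By Chebyshev's inequality, we can therefore estimate $\sum_ip_i\ip T{v_i^{\otimes n}}$ to error $\eta_0$, with failure probability $\tau$, from $\eta_0^{-2}\tau^{-1}$ fresh samples whenever $\|T\|\le1$. This is efficient if $T$ can be evaluated efficiently on rank-one tensors.

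\begin{lemma}[Iterated projection, after \cite{LL22,DK25}]\label{lem:compress}
With $\poly(d,m,1/\pmin,1/\tau)$ samples and time, we can construct linear maps $U_j$ on $(\R^{d+1})^{\otimes j}$ for $0\le j\le m$ with the following properties. Each has at most $k$ rows, these are orthonormal, and it can be applied to a rank-one tensor in polynomial time. With probability at least $1-\tau$, for all $i,l\in[k]$ and $j\le m$,
\begin{equation}\label{eq:compress}
\big|\ip{U_jv_i^{\otimes j}}{U_jv_l^{\otimes j}}-\ip{v_i}{v_l}^j\big|\le\frac1{m+1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $U_0=1$. Given $U_{j-1}$, put $\psi_i=(U_{j-1}\otimes I)v_i^{\otimes j}$ and $S=\sum_ip_i\psi_i\psi_i^\top$. This matrix has size at most $k(d+1)$ and rank at most $k$. Lemma~\ref{lem:split} with $n=2j$ gives a symmetric estimate $\hat S$ with operator norm error at most $\eta_0=\pmin/(2m(m+1))$. Let the rows of $O_j$ be the top $k$ eigenvectors of $\hat S$ (all of them if there are fewer), and set $U_j=O_j(U_{j-1}\otimes I)$. This recursion also evaluates $U_j$ on rank-one tensors.

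The discarded eigenvalues of $\hat S$ are at most $\eta_0$, so $S\preceq2\eta_0I$ as a form on the discarded subspace. Hence $\|\psi_i\|^2-\|O_j\psi_i\|^2\le2\eta_0/\pmin$. As $\|v_i\|\le1$, the quantity $\|v_i\|^{2j}-\|U_jv_i^{\otimes j}\|^2=\|(I-U_j^\top U_j)v_i^{\otimes j}\|^2$ grows by at most $2\eta_0/\pmin$ per step. It thus stays at most $1/(m+1)$, and Cauchy--Schwarz gives \eqref{eq:compress}.
\end{proof}

The \emph{feature vector} of component $i$ is the concatenation
\[
\Phi_i=\kappa_i\,\big(U_0v_i^{\otimes0},\,U_1v_i^{\otimes1},\,\dots,\,U_mv_i^{\otimes m}\big),
\]
which has dimension at most $k(m+1)$. Consider the moments
\begin{equation}\label{eq:moments}
\sum_ip_i\Phi_i\qquad\text{and}\qquad\sum_ip_i\,\Phi_i\otimes\Phi_i\otimes b_i^{\otimes e}\quad(e=0,1,2).
\end{equation}
Recall that $\kappa_i$ and the entries of $h\kappa_ib_i$ are the coordinates of $v_i$. So each entry of \eqref{eq:moments} has the form $h^{-e}\sum_ip_i\ip T{v_i^{\otimes n}}$, where $e\le2$, $n\le2m+2$, and $T$ is a tensor product of rows of the $U_j$ and standard basis vectors. These entries are therefore at most $h^{-2}$ in absolute value, and can be estimated to any inverse-polynomial accuracy in polynomial time.

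\subsection{Approximating the Cauchy Kernel}\label{sec:kernel}

In the next lemma only one of the two regressors has to be near the center. This lets us ignore where the others lie.

\begin{lemma}\label{lem:kernel}
Given $P\ge1$ and $\zeta\in(0,1)$, let $\Lambda=48P/\zeta$, $h=c_0\Lambda^{-3}$ and $m=\lceil2h^{-2}\log(3/h^2)\rceil$, where $c_0$ is a small constant. Assume \eqref{eq:compress}. For every $l$ with $\|b_l\|\le P$ there is a vector $\phi_l$ with $\|\phi_l\|\le1$ and
\[
\big|\ip{\phi_l}{\Phi_i}-C_{li}\big|\le\frac{\zeta}{1+\delta_{li}}\qquad\text{for all }i\in[k].
\]
\end{lemma}
\begin{proof}
Let $\vartheta=\exp(-h^2(1-\sigma^2/\rho^2))\le1$ and $\phi_l=h^2(\vartheta^jU_jv_l^{\otimes j})_{j=0}^m$. Fix $i$ and write
\[
\delta=\delta_{li},\qquad X=h^2(1+\delta^2/2)=h^2/C_{li},\qquad Y=h^2\ip{b_l}{b_i}.
\]
Direct computation gives $z:=\vartheta\ip{v_l}{v_i}=e^{-X}e^{-Y}(1+Y)$.

For all real $Y$ we have $e^{-Y}|1+Y|\le e^{Y^2}$. Indeed, the left side is at most $1$ if $Y\ge-1$, and otherwise $|Y|-1\le e^{Y^2-|Y|}$. Also $Y^2\le2h^4P^2(P^2+\delta^2)\le X/2$. Therefore
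\begin{equation}\label{eq:z}
|z|\le e^{-X/2},\qquad\frac1{1-|z|}\le1+\frac2X\le\frac3{h^2}.
\end{equation}
The case $i=l$ gives $\|\phi_l\|^2\le3h^2\le1$. By \eqref{eq:compress}, \eqref{eq:z} and the choice of $m$,
\[
\Big|\ip{\phi_l}{\Phi_i}-\frac{h^2\kappa_i}{1-z}\Big|\le h^2\kappa_i\Big(1+\frac{|z|^{m+1}}{1-|z|}\Big)\le2h^2\kappa_i\le\frac{6h}{1+\delta}.
\]
The last step uses $(1+\delta)\kappa_i\le1+P+\|b_i\|\kappa_i\le3/h$. It remains to bound
\[
D:=(1+\delta)\Big|\frac{h^2\kappa_i}{1-z}-C_{li}\Big|.
\]

If $\delta\ge\Lambda$, then $(1+\delta)C_{li}\le4/\Lambda$, and \eqref{eq:z} gives $D\le(1+\delta)(h^2\kappa_i+3C_{li})\le3h+12/\Lambda$.

If $\delta<\Lambda$, then $X$, $|Y|$ and $1-\kappa_i$ are all $O(h^2\Lambda^2)$. Since $X\ge h^2$, we get $1-z=X+O(h^4\Lambda^4)=X(1+O(h^2\Lambda^4))$. As $(1+\delta)C_{li}\le2$, it follows that $D=O(h^2\Lambda^4)$.

In both cases $6h+D\le\zeta$ when $c_0$ is small enough.
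\end{proof}

\subsection{Isolating a Component}\label{sec:locate}

Let $B=100k^2$. Call $g\in\R^d$ \emph{good} if $\|g\|\le B\sqrt d$ and
\[
B^{-1}\|w_i-w_j\|\le|\ip g{w_i-w_j}|\le B\|w_i-w_j\|\qquad\text{for all }i,j.
\]
For $g\sim\N(0,I_d)$ each pair fails with probability at most $1/B$, so $g$ is good with probability at least $0.99$. Fix a good $g$. For a vector $f$ we abbreviate $f_l=\ip f{\Phi_l}$.

\begin{algorithm}[ht]
\caption{\textsc{Locate}$(a,\rho,P,\zeta,\xi,K)$}\label{alg:locate}
\begin{algorithmic}[1]
\State Take $h,m$ from Lemma~\ref{lem:kernel}, construct $U_0,\dots,U_m$, and estimate the moments \eqref{eq:moments}.
\State Set $\gamma=\pmin/(45K^2)$.
\For{$t\in\xi\Z$ with $|t|\le BP\sqrt d+\xi$}
\State Estimate $H_t=\sum_lp_l\big(1-(\ip g{b_l}-t)^2/\xi^2\big)\Phi_l\Phi_l^\top$ to operator norm error $\gamma$.
\If{the estimate has top eigenvalue at least $2\gamma$, with unit eigenvector $f$,}
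\State Compute estimates $\hat b,\hat p$, each with error at most $\xi$, of
\[
\bar b=\frac{\sum_lp_lf_l^2b_l}{\sum_lp_lf_l^2},\qquad \bar p=\frac{(\sum_lp_lf_l)^2}{\sum_lp_lf_l^2}.
\]
\State Add $(\hat w,\hat p)$ to the output list, where $\hat w=a+\rho\hat b$.
\EndIf
\EndFor
\end{algorithmic}
\end{algorithm}

All quantities in Algorithm~\ref{alg:locate} are functions of the moments \eqref{eq:moments}. When the test passes, the denominators are at least $f^\top H_tf\ge\gamma$. So inverse-polynomial accuracy in the first line suffices for all later estimates. We say that a call \emph{succeeds} if \eqref{eq:compress} holds and all estimates are as accurate as stated. Success with probability $1-\tau$ costs a polynomial in $d,1/\pmin,P,1/\zeta,1/\xi,K$ and $1/\tau$.

\begin{lemma}\label{lem:locate}
Suppose that $g$ is good and the call succeeds.
\begin{enumerate}
\item \textbf{(Soundness)} For each output $(\hat w,\hat p)$ there is an $i$ with
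\begin{equation}\label{eq:sound}
\|\hat w-w_i\|\le3B\xi\rho,\qquad|\hat p-p_i|\le\xi+\frac{8B\xi}{\min_{l\ne i}\delta_{li}}.
\end{equation}
\item \textbf{(Completeness)} Suppose that $\|b_i\|\le P$ and some vector $f$ satisfies
\begin{equation}\label{eq:witness}
\|f\|\le K,\qquad f_i\ge\frac12,\qquad\delta_{li}|f_l|\le\frac{\xi\sqrt{\pmin}}{6B}\quad\text{for all }l.
\end{equation}
Then some output satisfies \eqref{eq:sound} for this $i$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $t$ passes the test with eigenvector $f$, and let $\pi$ be the probability vector with $\pi_l\propto p_lf_l^2$. Since $f^\top H_tf>0$, we have $\sum_l\pi_l(\ip g{b_l}-t)^2\le\xi^2$. So some $i$ has $|\ip g{b_i}-t|\le\xi$. We show that \eqref{eq:sound} holds for \emph{every} such $i$.

As $g$ is good,
\[
\sum_l\pi_l\delta_{li}^2\le B^2\sum_l\pi_l\ip g{b_l-b_i}^2\le4B^2\xi^2.
\]
Thus $\|\bar b-b_i\|\le2B\xi$, which gives the first bound. Also $u:=\sqrt{1-\pi_i}\le2B\xi/\min_{l\neq i}\delta_{li}$. Now $\sqrt{\bar p}=|\sum_l\pm\sqrt{p_l\pi_l}|\le1$. The terms with $l\ne i$ contribute at most $u$ by Cauchy--Schwarz, and $\sqrt{p_i\pi_i}$ is within $u$ of $\sqrt{p_i}$. So $|\bar p-p_i|\le4u$, which gives the second bound.

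For completeness, take a grid point $t$ within $\xi/2$ of $\ip g{b_i}$. Then $(\ip g{b_l}-t)^2/\xi^2\le\frac12+2B^2\delta_{li}^2/\xi^2$, so the vector in \eqref{eq:witness} has
\[
f^\top H_tf\ge\frac12p_if_i^2-\frac{2B^2}{\xi^2}\sum_lp_lf_l^2\delta_{li}^2\ge\frac{\pmin}8-\frac{\pmin}{18}\ge3\gamma\|f\|^2.
\]
Hence $t$ passes the test, and the first part of the proof applies to $i$.
\end{proof}

\subsection{Algorithm Specification and Proof of Correctness}\label{sec:learn}

The algorithm first finds a center within $\poly(1/\pmin)\cdot\rho$ of each regressor. It then tries decreasing guesses for $\lambda(\rho)$ until it sees $k$ distinct components. To \emph{prune} a list at radius $u$ is to keep a maximal sublist whose vectors $\hat w$ are pairwise more than $u$ apart.

\begin{algorithm}[ht]
\caption{\textsc{Learn}$(\rho,\epsilon)$}\label{alg:learn}
\begin{algorithmic}[1]
\State Draw $g\sim\N(0,I_d)$. Set $\xi_0=12B/\sqrt{\pmin}$, $E=3B\xi_0$ and $P_0=6E$.
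\State Set $J=\max(0,\lceil\log_2(R/\rho)\rceil)$ and $\calA_J=\{0\}$.
\For{$j=J,J-1,\dots,1$}
\State Pool the outputs of \textsc{Locate}$(a,2^j\rho,P_0,1/2,\xi_0,1)$ over $a\in\calA_j$.
\State Prune at radius $2E\cdot2^j\rho$, and let $\calA_{j-1}$ be the remaining vectors.
\EndFor
\For{$\lambda=1,1/2,1/4,\dots$}
\State Set $\xi=\epsilon\sqrt\lambda/(50B)$, $\omega=\xi\sqrt{\pmin}/(6B)$, $K=\sqrt k/\lambda$, $L=4kK/\omega$, $\zeta=\omega/(2kKL)$.
\State Pool the outputs of \textsc{Locate}$(a,\rho,P_0+kL,\zeta,\xi,K)$ over $a\in\calA_0$.
\State Prune at radius $\rho\sqrt\lambda/2$. If $k$ pairs remain, return them.
\EndFor
\end{algorithmic}
\end{algorithm}

We allow failure probability $1/(100k(J+1))$ for each call in the first loop and $\lambda/(100k)$ for each call in the second. As long as $|\calA_j|\le k$, these sum to at most $0.03$. From now on assume that $g$ is good and all calls succeed.

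\begin{claim}\label{claim:cover}
For $0\le j\le J$, we have $|\calA_j|\le k$, and each $w_i$ is within $P_02^j\rho$ of $\calA_j$.
\end{claim}
\begin{proof}
This holds for $j=J$. Assume it for some $j\ge1$ and work at scale $\rho'=2^j\rho$. Given $i$, take a center within $P_0\rho'$ of $w_i$, and let $f=\phi_i$ be the vector from Lemma~\ref{lem:kernel}. Then $f_i\ge1/2$ and $\delta_{li}|f_l|\le\delta_{li}C_{li}+1/2\le2$, so \eqref{eq:witness} holds with $\xi_0$. By Lemma~\ref{lem:locate}, each regressor is within $E\rho'$ of an output, and each output is within $E\rho'$ of a regressor. After pruning, no two vectors are this close to the same regressor, so at most $k$ remain. Each regressor is within $3E\rho'=P_0\rho'/2$ of one of them.
\end{proof}

\begin{claim}\label{claim:fine}
In a round with $\lambda\le\lambda(\rho)$, every $i$ has an output satisfying \eqref{eq:sound}.
\end{claim}
\begin{proof}
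Take $a\in\calA_0$ with $\|b_i\|\le P_0$. Join $j$ and $l$ by an edge if $\delta_{jl}\le L$, and let $S$ be the connected component of $i$. Each $l\in S$ has $\delta_{li}\le(k-1)L$, so Lemma~\ref{lem:kernel} provides $\phi_l$. The principal submatrix $C_S$ has least eigenvalue at least $\lambda$, so $c=C_S^{-1}e_i$ satisfies $\|c\|_1\le K$. Put $f=\sum_{l\in S}c_l\phi_l$. Then $\|f\|\le K$ and $f_i\ge1-K\zeta\ge1/2$.

Fix $j\in[k]$ and let $u_j=\sum_{l\in S}c_lC_{lj}$. For $l\in S$ we have $\delta_{ji}\le kL(1+\delta_{jl})$. Therefore
\[
\delta_{ji}|f_j-u_j|\le kLK\zeta=\omega/2.
\]
If $j\in S$, then $\delta_{ji}u_j=0$ by the choice of $c$. If $j\notin S$, then every $l\in S$ has $\delta_{jl}>L$. Hence $\delta_{ji}\le k\delta_{jl}$ and $\delta_{ji}C_{lj}\le2k/L$, which gives $\delta_{ji}|u_j|\le2kK/L=\omega/2$. So $\delta_{ji}|f_j|\le\omega$ for all $j$, and \eqref{eq:witness} holds.
\end{proof}

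\begin{proof}[Proof of Theorem~\ref{thm:alg}]
In any round of the second loop, each output is within $0.06\,\epsilon\sqrt\lambda\rho$ of a regressor. Suppose $k$ pairs survive pruning. Then they belong to $k$ different regressors, and so $\delta_{ij}\ge0.38\sqrt\lambda$ for all $i\ne j$. By \eqref{eq:sound}, each weight has error at most $\xi+0.16\epsilon/0.38\le\epsilon$. Thus whatever the algorithm returns is correct.

Now consider a round with $\lambda\le\lambda(\rho)$. For $i\neq j$ we have $\lambda\le1-C_{ij}\le\delta_{ij}^2/2$. So outputs that belong to different regressors are more than $\rho\sqrt\lambda/2$ apart. By Claim~\ref{claim:fine}, exactly $k$ pairs survive. The algorithm therefore stops with $\lambda\ge\lambda(\rho)/2$, and every call up to that point has polynomially bounded cost.
\end{proof}

\section{Conditioning of Separated Regressors}\label{sec:cond}

We now prove the eigenvalue bound.

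\begin{theorem}\label{thm:cond}
If $w_1,\dots,w_k\in\R^d$ have separation $\Delta$ and $s\ge1$, then $\lambda(s\Delta)\ge e^{-O(\Psi(k,s))}$.
\end{theorem}

Run \textsc{Learn}$(s\Delta,\epsilon/s)$ and note that $\log s=O(\Psi(k,s))$. This gives the formal version of Theorem~\ref{thm:inf-upper}.

\begin{corollary}\label{cor:main}
Let $\calD$ be an MLR with separation $\Delta$ and $\sigma\le s\Delta$, where $\Delta$ and $s\ge1$ are given. For any $\epsilon\in(0,1)$, with probability at least $9/10$ one can recover all regressors to error $\epsilon\Delta$ and all weights to error $\epsilon$, with sample and time complexity
\[
\poly\big(d,\,1/\pmin,\,1/\epsilon,\,\log(2+R/\Delta)\big)\cdot e^{O(\Psi(k,s))}.
\]
\end{corollary}

Section~\ref{sec:box} shows that a signed measure on separated points of a torus has a noticeable Fourier coefficient of low frequency. Section~\ref{sec:transfer} transfers this to the Cauchy kernel.

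\subsection{Finding a Fourier Coefficient in a Small Box}\label{sec:box}

The point of the next lemma is that the $z_j$ need only be separated at frequency $q\approx M\log M$, whereas the conclusion uses frequencies below $M$. We write $z^\alpha=\prod_az_a^{\alpha_a}$.

\begin{lemma}\label{lem:box}
Let $r\ge\log k$, $M$ and $q$ be positive integers with $q\le M\log M/80$. Let $z_1,\dots,z_k\in\mathbb C^r$ have entries of modulus one, and suppose that
\begin{equation}\label{eq:code}
\frac1r\sum_{a=1}^r|z_{i,a}^q-z_{j,a}^q|^2\ge\frac12\qquad\text{for all }i\ne j.
\end{equation}
Then for every $\nu\in\R^k$ there is an $\alpha\in\Z^r$ with $\|\alpha\|_\infty<M$ and $\big|\sum_j\nu_jz_j^\alpha\big|\ge(2k)^{-M^3}\|\nu\|_1$.
\end{lemma}

\begin{proof}
Assume $\|\nu\|_1=1$. Let $\beta=M^{-3}$ and $\mathcal B=\{0,\dots,M-1\}^r$. For $\theta\in\R^r$ define the $\mathcal B\times k$ matrix
\[
A(\alpha,j)=e^{\ip\theta\alpha/2}\,|\nu_j|^{1/2}z_j^\alpha,
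\]
and put $\Gamma=A^*A$, $\Sigma=AA^*$ and $T=\tr\Gamma^\beta=\tr\Sigma^\beta$. The kernel of $A$ does not depend on $\theta$, so $T$ is a smooth positive function of $\theta$. Moreover,
\begin{equation}\label{eq:T}
\tr\Gamma=\sum_{\alpha\in\mathcal B}e^{\ip\theta\alpha},\qquad(\tr\Gamma)^\beta\le T\le k(\tr\Gamma)^\beta.
\end{equation}
So $\log T$ grows at most linearly, and $\log T-\beta\|\theta\|^2/2$ attains its maximum. Fix $\theta$ to be a maximizer. Let $F=\Sigma^{\beta/2}/\sqrt T$, so that $\|F\|_F=1$. Our first claim is that this choice of $\theta$ concentrates $F$ near its diagonal.

\begin{claim}\label{claim:tilt}
For each $a\in[r]$, we have $0\le\theta_a\le M$ and $\sum_{\alpha,\alpha'}(\alpha_a-\alpha_a')^2|F_{\alpha\alpha'}|^2\le4$.
\end{claim}
\begin{proof}
Let $N=\diag(\alpha_a)_{\alpha\in\mathcal B}$. Let $\gamma_i$ be the nonzero eigenvalues of $\Sigma$, with orthonormal eigenvectors $u_i$. Replacing $\theta_a$ by $\theta_a+t$ turns $\Gamma$ into $A^*e^{tN}A$. On $(\ker A)^\perp$, in the basis of right singular vectors of $A$, this matrix has entries $\sqrt{\gamma_i\gamma_j}\,u_i^*e^{tN}u_j$. If $\gamma_i/\gamma_j=e^{2x}$, then
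\[
\gamma_i\gamma_j\,\frac{\gamma_i^{\beta-1}-\gamma_j^{\beta-1}}{\gamma_i-\gamma_j}=-(\gamma_i\gamma_j)^{\beta/2}\,\frac{\sinh((1-\beta)x)}{\sinh x}\ge-(\gamma_i\gamma_j)^{\beta/2}.
\]
So Fact~\ref{fact:matrix}(d) gives $\partial_aT=\beta\tr(\Sigma^\beta N)$ and
\[
\partial_a^2T\ge\beta\tr(\Sigma^\beta N^2)-\beta\tr(\Sigma^{\beta/2}N\Sigma^{\beta/2}N)=\frac{\beta T}2\|NF-FN\|_F^2.
\]
At the maximizer, the first-order condition says $\theta_a=\tr(\Sigma^\beta N)/T\in[0,M]$. The second-order condition says $\partial_a^2T/T\le\beta+(\partial_aT/T)^2\le\beta+\beta^2M^2\le2\beta$. Hence $\|NF-FN\|_F^2\le4$, which is the claimed bound.
\end{proof}

Let $\pi(\alpha)=(\Sigma^\beta)_{\alpha\alpha}/T$, a probability distribution on $\mathcal B$. An \emph{$a$-line} is a set of $M$ points of $\mathcal B$ that agree outside coordinate $a$. Define
\[
\mu_a=\sum_{a\text{-lines }\ell}\ \min_{\alpha\in\ell}\pi(\alpha).
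\]
Because $F$ has low rank and is concentrated near its diagonal, $\pi$ has low entropy. It therefore cannot be spread along many whole lines.

\begin{claim}\label{claim:entropy}
$\frac1r\sum_a\mu_a\le\frac4{M\log M}$.
\end{claim}
\begin{proof}
Draw $(\alpha,\alpha')$ with probability $|F_{\alpha\alpha'}|^2$. Both marginals equal $\pi$. By Claim~\ref{claim:tilt}, $\E|\alpha_a-\alpha'_a|\le2$. Gibbs' inequality against the distribution $2^{-|n|}/3$ on $\Z$ then gives $\mathrm H(\alpha_a-\alpha_a')\le\log3+2\log2\le3$. Thus $\mathrm H(\alpha,\alpha')\le\mathrm H(\pi)+3r$.

On the other hand, $F\succeq0$ has rank at most $k$. So $|F_{\alpha\alpha'}|^2\le F_{\alpha\alpha}F_{\alpha'\alpha'}$ and $\tr F\le\sqrt k$. By Gibbs' inequality again,
\[
\mathrm H(\alpha,\alpha')\ge2\sum_\alpha\pi(\alpha)\log\frac1{F_{\alpha\alpha}}\ge2\mathrm H(\pi)-\log k.
\]
Together these give $\mathrm H(\pi)\le3r+\log k\le4r$.

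Let $\alpha_{-a}$ denote the coordinates other than $a$. On an $a$-line $\ell$, the conditional law of $\alpha_a$ contains the uniform distribution with mixture weight $M\min_\ell\pi/\pi(\ell)$. Concavity of entropy gives $\mathrm H(\alpha_a\mid\alpha_{-a})\ge\mu_aM\log M$. Finally, $\sum_a\mathrm H(\alpha_a\mid\alpha_{-a})\le\mathrm H(\pi)$ by the chain rule.
\end{proof}

Next we show that a small $\mu_a$ makes $\Gamma^\beta$ almost invariant under $Z_a=\diag(z_{1,a},\dots,z_{k,a})$.

\begin{claim}\label{claim:shift}
$\|\Gamma^\beta-Z_a^*\Gamma^\beta Z_a\|_{\tr}\le2T(\mu_a+M^{-2})$.
\end{claim}
\begin{proof}
Let $A_-$ consist of the rows of $A$ with $\alpha_a\le M-2$, and put $\Gamma_-=A_-^*A_-$ and $\Sigma_-=A_-A_-^*$. The rows with $\alpha_a\ge1$ form the matrix $e^{\theta_a/2}A_-Z_a$. So $\Sigma_-$ and $e^{\theta_a}\Sigma_-$ are both principal submatrices of $\Sigma$. Applying Fact~\ref{fact:matrix}(b) to each, we get for $\alpha_a\le M-2$ that
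\[
(\Sigma_-^\beta)_{\alpha\alpha}\ge e^{-\beta M}\,T\max\big(\pi(\alpha),\pi(\alpha+e_a)\big).
\]
Along an $a$-line, bound the maximum below by its first argument before the minimizer of $\pi$, and by its second argument from the minimizer on. This counts every point of the line once, except the minimizer. Hence
\[
\tr\Gamma_-^\beta=\tr\Sigma_-^\beta\ge e^{-\beta M}T(1-\mu_a)\ge T(1-\mu_a-M^{-2}).
\]
We have $\Gamma_-\preceq\Gamma$, and also $Z_a^*\Gamma_-Z_a\preceq\Gamma$ because $\theta_a\ge0$. By Fact~\ref{fact:matrix}(a), the matrix $Z_a^*\Gamma_-^\beta Z_a$ lies below both $\Gamma^\beta$ and $Z_a^*\Gamma^\beta Z_a$. Each of these has trace $T$, so each is within $T(\mu_a+M^{-2})$ of it in trace norm.
\end{proof}

Let $W=\Gamma^{\beta/2}/\sqrt T$, so that $\|W\|_F=1$. Apply Claim~\ref{claim:shift} $q$ times with the triangle inequality, and then Fact~\ref{fact:matrix}(c):
\[
\sum_{i,j}|W_{ij}|^2\,|z_{i,a}^q-z_{j,a}^q|^2=\|W-Z_a^{-q}WZ_a^q\|_F^2\le2q(\mu_a+M^{-2}).
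\]
Averaging over $a$ and using \eqref{eq:code} and Claim~\ref{claim:entropy}, we obtain $\sum_{i\ne j}|W_{ij}|^2\le20q/(M\log M)\le1/4$.

Let $S$ be a diagonal $\pm1$ matrix with $S_{jj}|\nu_j|=\nu_j$. The last bound gives $\tr(WSWS)=\sum_{i,j}S_{ii}S_{jj}|W_{ij}|^2\ge1/2$. Let $\tilde S$ be $S$ written in an eigenbasis of $\Gamma$, with eigenvalues $\gamma_1,\dots,\gamma_k$. Since $\sum_{i,j}|\tilde S_{ij}|^2=k$, Jensen's inequality gives
\[
\frac T2\le\sum_{i,j}(\gamma_i\gamma_j)^{\beta/2}|\tilde S_{ij}|^2\le k\Big(\sum_{i,j}\gamma_i\gamma_j|\tilde S_{ij}|^2\Big)^{\beta/2}=k\,\|ASA^*\|_F^\beta.
\]
The $(\alpha,\alpha')$ entry of $ASA^*$ is $e^{\ip\theta{\alpha+\alpha'}/2}\sum_j\nu_jz_j^{\alpha-\alpha'}$. So if $m_*=\max_{\|\alpha\|_\infty<M}|\sum_j\nu_jz_j^\alpha|$, then $\|ASA^*\|_F\le m_*\tr\Gamma$. By \eqref{eq:T} we conclude that $T/2\le k\,m_*^\beta\,T$, that is, $m_*\ge(2k)^{-M^3}$.
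\end{proof}

\subsection{From Fourier Coefficients to the Least Eigenvalue}\label{sec:transfer}

Rescale so that $\Delta=1$, and let $C=C(s)$. Equip $\mathbb C^k$ with the norm $\|c\|_C=(c^*Cc)^{1/2}$, and use the same symbol for the induced operator norm. For $\omega\in\R^d$ let $D_\omega=\diag(e^{\iu\ip\omega{w_j}})_{j\in[k]}$. Then $\|D_{\omega+\omega'}\|_C\le\|D_\omega\|_C\|D_{\omega'}\|_C$, so we may reach a frequency in many small steps. The cost of one step does not depend on $d$.

\begin{lemma}\label{lem:cost}
If $\omega\sim\N(0,t^2I_d)$, then $\E\|D_\omega\|_C^2\le ke^{t^2s^2}$.
\end{lemma}
\begin{proof}
The matrix $\E[D_\omega^*CD_\omega]$ is the entrywise product of $C$ and $G(t^2)$. By \eqref{eq:rep}, it equals
\[
\int_0^\infty e^{-u}G(u/s^2+t^2)\,du=e^{t^2s^2}\int_{t^2s^2}^\infty e^{-u}G(u/s^2)\,du\preceq e^{t^2s^2}C.
\]
Now use $\|D_\omega\|_C^2\le\tr(C^{-1}D_\omega^*CD_\omega)$.
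\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cond}]
\emph{Case 1: $s\le k$.} Set
\[
r=\lceil300\log k\rceil,\qquad M=\max(30,\lceil s^{1/4}\rceil),\qquad q=\lfloor M\log M/80\rfloor\ge1,\qquad n=\lceil s/q\rceil.
\]
Draw independent $g_1,\dots,g_r\sim\N(0,I_d)$ and put $z_{j,a}=e^{\iu\ip{g_a}{w_j}/q}$. For $i\ne j$, the variables $|z_{i,a}^q-z_{j,a}^q|^2\in[0,4]$ have mean at least $2-2e^{-1/2}>0.786$. By Hoeffding's inequality, a given pair violates \eqref{eq:code} with probability at most $k^{-3}$. So \eqref{eq:code} holds with probability at least $3/4$.

For $b\in\{0,\pm1\}^r$ let $\omega_b=\sum_ab_ag_a/(qn)$. This vector has law $\N(0,t^2I_d)$ with $t^2s^2\le r$. By Lemma~\ref{lem:cost} and Markov's inequality, with probability at least $1/2$ every $b$ satisfies $\|D_{\omega_b}\|_C^2\le2k(3e)^r\le e^{4r}$. Fix $g_1,\dots,g_r$ for which both events hold.

Let $c\in\R^k$ be a unit vector, and assume without loss of generality that $|c_1|\ge k^{-1/2}$. Apply Lemma~\ref{lem:box} to $\nu_j=C_{1j}c_j$, which has $\|\nu\|_1\ge k^{-1/2}$. For the resulting $\alpha$, the frequency $\omega=\sum_a\alpha_ag_a/q$ is a sum of $Mn$ vectors of the form $\omega_b$. Since $\|e_1\|_C=1$,
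\[
k^{-1/2}(2k)^{-M^3}\le\Big|\sum_j\nu_jz_j^\alpha\Big|=|e_1^*CD_\omega c|\le\|D_\omega c\|_C\le e^{2rMn}\|c\|_C.
\]
We have $Mn\le M+160s/\log M$. Therefore
\[
\log\frac1{\lambda(s)}\le\log k+2M^3\log2k+4r\Big(M+\frac{160s}{\log M}\Big)=O\Big(\frac{s\log k}{\log2s}\Big).
\]

\emph{Case 2: $s>k$.} Case 1 gives $\lambda(k)\ge e^{-O(k)}$, and we compare $C(s)$ with $C(k)$. For $c\in\R^k$ and $g\sim\N(0,I_d)$, let $f(t)=\sum_jc_je^{\iu t\ip g{w_j}/s}$ and $Q=\int_0^\infty|f(t)|^2\,2te^{-t^2}dt$. By \eqref{eq:rep},
\[
c^\top C(s)c=\E Q,\qquad c^\top C(k)c=\E\int_0^\infty|f(ts/k)|^2\,2te^{-t^2}dt.
\]
By Markov's inequality, $|f|^2\le e^{4k}Q$ on a set $E$ that fills at least half of $[\sqrt k,2\sqrt k]$. For $t\ge0$ take $I=[0,(2\sqrt k+t)s/k]$, so that $|I|/|E|\le4e^{t/(2\sqrt k)}s/k$. Fact~\ref{fact:nazarov} gives
\[
|f(ts/k)|^2\le(4A_0s/k)^{2k}\,e^{t\sqrt k}\,e^{4k}Q.
\]
Since $\int_0^\infty e^{t\sqrt k}\,2te^{-t^2}dt\le2e^{k/2}$, we obtain $c^\top C(k)c\le(2s/k)^{O(k)}\,c^\top C(s)c$. Hence $\lambda(s)\ge(2s/k)^{-O(k)}$.
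\end{proof}

\section{Sample Complexity Lower Bounds}\label{sec:lower}

We prove one lower bound for each fixed mixture and one for the worst separated mixture. Recall that distinguishing two distributions at total variation distance $\tau$, with success probability $2/3$, takes at least $1/(3\tau)$ samples.

\begin{theorem}\label{thm:instance}
For every MLR $\calD$ with $\sigma>0$ there is an MLR $\calD'$ with the same noise rate, whose regressors are a proper subset of those of $\calD$, such that $\tvd(\calD,\calD')\le8k\,\lambda(\sigma)^{1/5}$.
\end{theorem}

The mixture $(\calD+\calD')/2$ is even closer to $\calD$. It has the same regressors, all its weights are at least $\pmin/2$, and one weight has been halved. This gives the converse in Theorem~\ref{thm:inf-instance}.

\begin{theorem}\label{thm:lower}
Let $k$ and $s$ exceed a sufficiently large constant, and let $d\ge\log k$. There are two MLRs with $k$ components, separation $\Delta$, noise rate $s\Delta$, weights at least $1/(3k)$ and regressors of norm $O(k\Delta)$, with the following properties. Some regressor of the first is at distance at least $\Delta$ from every regressor of the second, and their total variation distance is $e^{-\Omega(\Psi(k,s))}$.
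\end{theorem}

The excluded ranges are easy. For bounded $s$ we have $e^\Psi=k^{O(1)}$, and $\Omega(k)$ samples are needed to see every component. For bounded $k$ we have $e^\Psi=(2s)^{O(1)}$, and $\Omega(s^2)$ samples are needed to detect that one regressor has moved by $\Delta$.

Both theorems rest on the following estimate, in which $\|\cdot\|_1$ is the $L^1$ norm of a density.

\begin{lemma}\label{lem:l1}
If $c\in\R^k$ is a unit vector and $\lambda=c^\top C(\sigma)c$, then $\|\sum_ic_i\calD_{w_i}\|_1\le2k\lambda^{1/5}$.
\end{lemma}
\begin{proof}
Rescale so that $\sigma=1$. Let $\varphi$ be the standard normal density and $f_x(y)=\sum_ic_i\varphi(y-\ip{w_i}x)$. The norm in question is $\E_x\|f_x\|_1$. Gaussian integration gives
\[
\E_x\|f_x\|_2^2=\sum_{i,j}\frac{c_ic_j}{\sqrt{2\pi(2+\|w_i-w_j\|^2)}}=\frac1{2\pi}\int_0^\infty u^{-1/2}e^{-u}\,c^\top G(u)c\,du\le\frac{3\sqrt{k\lambda}}{2\pi}\le\frac{\sqrt{k\lambda}}2,
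\]
where we split the integral at $u=\lambda/k$ and used \eqref{eq:rep}. Apply Cauchy--Schwarz on the set of $y$ within $L$ of some $\ip{w_i}x$, and Chebyshev's inequality outside it. This gives $\|f_x\|_1\le\sqrt{2kL}\,\|f_x\|_2+\sqrt k/L^2$. Take expectations and set $L=\lambda^{-1/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:instance}]
Let $c$ be a unit eigenvector for $\lambda(\sigma)$, and let $\tau=2k\lambda(\sigma)^{1/5}$. We may assume $\tau\le1/2$, as otherwise the bound is trivial. Lemma~\ref{lem:l1} implies $|\sum_ic_i|\le\tau$. So $c'=c-(\sum_ic_i)\,p$ has sum zero, $\|c'\|_1\ge1/2$ and $\|\sum_ic_i'\calD_{w_i}\|_1\le2\tau$. Increase $t$ from $0$ until a coordinate of $p-tc'$ vanishes, and let $\calD'$ have these weights. Then $t\|c'\|_1\le2$, so $t\le4$ and $\tvd(\calD,\calD')\le4\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $\Delta=1$ and $\bar s=\min(s,k)$, and set
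\[
n=\lfloor\bar s/12\rfloor,\qquad D=\Big\lfloor\frac{\log(k/2)}{\log3n}\Big\rfloor,\qquad k_0=(3n)^D,\qquad m=(n-1)D.
\]
Then $1\le D\le d$, $k_0\le k/2$ and $m=\Omega(\bar s\log k/\log\bar s)$. By comparing volumes, the ball of radius $3n$ in $\R^D$ contains a set $S=\{w_1,\dots,w_{k_0}\}$ with separation $1$. The polynomials of degree at most $m$ on $\R^D$ form a space of dimension $\binom{nD}D\le(en)^D<k_0$. So there is a unit vector $c$ with $\sum_ic_if(w_i)=0$ for every such polynomial $f$.

Put $x_{ij}=\|w_i-w_j\|^2/(2s^2)\le\bar s^2/(8s^2)$, and expand
\[
C(s)_{ij}=\sum_{l=0}^m(-x_{ij})^l+\frac{(-x_{ij})^{m+1}}{1+x_{ij}}.
\]
Each monomial in the sum has degree at most $m$ in $w_i$ or in $w_j$, so it contributes nothing to $c^\top C(s)c$. Hence
\begin{equation}\label{eq:small}
c^\top C(s)c\le k\Big(\frac{\bar s^2}{8s^2}\Big)^m\le k\,e^{-\Omega(\Psi(k,s))}.
\end{equation}

Assume that $|c_1|$ is the largest of the $|c_i|$, and let $\mu=(1,2,\dots,2)$ and $\mu'=\mu-c/c_1$. Then $\mu'_1=0$, and all other entries of $\mu$ and $\mu'$ lie in $[1,3]$. Choose a translate $S'$ of $S$ and a set $S''$ of $k-2k_0+1$ further points, so that all $k+1$ points have separation $1$ and norm $O(k)$.

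The first mixture has weights proportional to $\mu$ on $S$, to $\mu'$ on $S'$, and to $1$ on each point of $S''$. The second exchanges $\mu$ and $\mu'$. Each has exactly $k$ components, and they share a normalizing constant in $[k,3k]$. The point $w_1$ occurs only in the first. Their difference is a combination of two signed measures, on $S$ and on $S'$, each with coefficient vector $c$. Since $|c_1|\ge k^{-1/2}$ and $C(s)$ is invariant under translation, Lemma~\ref{lem:l1} and \eqref{eq:small} bound the total variation distance by $\poly(k)\,e^{-\Omega(\Psi(k,s))}$. The polynomial factor is absorbed because $\Psi(k,s)/\log k\to\infty$ as $\min(k,s)\to\infty$.
\end{proof}

\end{document}
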